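\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\C{\mathbb C}
\def\D{\mathbb D}
\def\Z{\mathbb Z}
\def\T{\mathcal T}
\def\G{\mathcal G}
\def\re{\operatorname{Re}}
\def\Jac{\operatorname{Jac}}
\newtheorem{la}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{dca}{Denjoy-Carleman-Ahlfors Theorem}
\newtheorem*{bls}{Bedford-Lyubich-Smillie Theorem}
\newtheorem*{wl}{Walsh-Lebesgue Theorem}

\begin{document}
\title[Critical points in basins]{Critical points in attracting and
semi-parabolic basins of complex H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial automorphism of $\C^2$ of dynamical degree
$d\geq2$. We show that in every attracting or semi-parabolic basin of
$f$, the strong stable foliation has a tangency with the unstable
manifold of every saddle point. This is a two-dimensional form of
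Fatou's theorem that a basin contains a critical point. For
semi-parabolic basins it was proved by Dujardin and Lyubich when
$|\Jac f|<d^{-2}$; we make no assumption on the Jacobian. It follows
that horn maps of semi-parabolic H\'enon maps always have critical
points. We also weaken the condition under which a tangency is known
to occur in each component of the intersection of the unstable
manifold with the basin.
\end{abstract}
\maketitle

\section{Introduction and results}
By a theorem of Fatou, every attracting or parabolic basin of a
rational function contains a critical point. An automorphism of $\C^2$
has no critical points in the usual sense, and their role is played by
tangencies between expanded and contracted curves. This paper is about
the existence of such tangencies in basins.

Throughout, $f$ is a polynomial automorphism of $\C^2$ of dynamical
degree $d\geq2$. By~\cite{FM} we may take $f$ to be a composition of
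H\'enon maps, of total degree~$d$. Its Jacobian is a constant~$b$. Let
$p$ be a fixed point with multipliers $\kappa_1,\kappa_2$, of one of
the following two kinds. (Periodic points, and multipliers which are
roots of unity, are covered by passing to an iterate.)
\medskip

a) The point $p$ is {\em attracting}: $|\kappa_2|\leq|\kappa_1|<1$.
Its basin $B$ carries a holomorphic function $\varphi$ with
$\varphi\circ f=\kappa_1\varphi$ and $d\varphi(p)\neq0$.
\medskip

b) The point $p$ is {\em semi-parabolic}: $\kappa_1=1$ and
$|\kappa_2|<1$. Its multiplicity is arbitrary. We let $B$ be the basin
of any one of its attracting petals. It carries a Fatou function
$\varphi$, which satisfies $\varphi\circ f=\varphi+1$.
\medskip

If $|\kappa_2|<|\kappa_1|$, then the level curves of $\varphi$ form
the {\em strong stable foliation} of~$B$. Let $q$ be a saddle periodic
point. Its unstable manifold $W^u(q)$ is an immersed copy of~$\C$, and
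we always give it the topology of~$\C$. Following Dujardin and
Lyubich~\cite{DL}, we call a point of $W^u(q)\cap B$ {\em critical} if
$W^u(q)$ is tangent there to a level curve of~$\varphi$.

Dujardin and Lyubich~\cite[Theorem~B]{DL} proved that if $B$ is
semi-parabolic and $|b|<d^{-2}$, then every component of
$W^u(q)\cap B$ contains a critical point. In~\cite[Appendix~A]{DL}
they treated attracting basins, again under additional assumptions
on~$f$. Critical points are the starting point of their construction
of homoclinic tangencies, and this is the step of their work which
needs the bound on the Jacobian. The same bound occurs in the
classification of invariant Fatou components by Lyubich and
Peters~\cite{LP}. To our knowledge, it has remained open whether a
basin must contain any critical point when no such assumption is made.
We show that it must.

\begin{theorem}\label{t1}
Let $B$ be an attracting or semi-parabolic basin of a polynomial
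automorphism of $\C^2$ of dynamical degree at least~$2$. Then for
every saddle periodic point $q$ the set $W^u(q)\cap B$ contains a
critical point.
\end{theorem}

These tangencies have finite order, by Lemma~\ref{nonconstant} below.
They can therefore be transferred to other curves. We denote by $G^+$
and $G^-$ the forward and backward Green functions of~$f$.

\begin{cor}
Let $\gamma$ be a holomorphic map from a plane domain to $\C^2$ such
that $G^+\circ\gamma$ is not harmonic. Then $\gamma$ is tangent to
level curves of $\varphi$ at infinitely many points. In particular,
the horn map of a semi-parabolic point of multiplicity two has
critical points.
\end{cor}

Horn maps in this setting were introduced by Bedford, Smillie and
Ueda~\cite{BSU}. Their covering properties were studied by Astorg and
Bianchi~\cite{AB}.

Our second result locates the critical points more precisely. Let
$\sigma:\C\to\C^2$ be the parametrization, with $\sigma(0)=p$ and
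$$f(\sigma(v))=\sigma(\kappa_2v),$$
of the curve $\{\varphi=0\}$ in case a), and of the strong stable
manifold of $p$ in case b). Let $K$ be the set of points whose full
orbit is bounded, and put $E=\sigma^{-1}(K)$. Multiplication by
$\kappa_2$ permutes the components of the interior of~$E$.

\begin{theorem}\label{t2}
Suppose that no component of the interior of $E$ is periodic under
multiplication by~$\kappa_2$. Then for every saddle periodic point
$q$, every component of $W^u(q)\cap B$ contains a critical point.
\end{theorem}

A periodic component is unbounded. If $|\kappa_2|<d^{-2}$, then
$\sigma$ has order less than $1/2$, and by Wiman's theorem all
components of $E$ are bounded. This is how the Jacobian is used
in~\cite{DL}, and it shows that Theorem~\ref{t2} contains
\cite[Theorem~B]{DL}. Theorem~\ref{t2} allows unbounded continua
in~$E$. We have not been able to decide whether its hypothesis can be
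dropped. Theorem~\ref{t1} needs no hypothesis on~$E$.

The difficulty is that the restriction of $\varphi$ to $W^u(q)\cap B$
might have asymptotic values instead of critical values. We show that
if its derivative omits $0$, then there are regions where this
derivative is extremely small. The same holds for many nearly parallel
pieces of $W^u(q)$, which come from a horseshoe. Comparing two such
pieces, and using that the Jacobian is constant, we obtain enough
control of these regions to reach a contradiction.

The theory of entire functions of finite order was applied to
polynomial dynamics by Eremenko and Levin~\cite{EL}, and to the
present question in~\cite{DL}. The idea of passing to regions where a
zero-free derivative is very small, so that the function itself is
almost constant, is due to Bergweiler and Eremenko~\cite{BE}.

Section~2 collects known facts and introduces coordinates in the
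basin. Section~3 contains the part of the argument common to both
theorems. Theorem~\ref{t1} and the Corollary are proved in Section~4,
and Theorem~\ref{t2} in Section~5.

\section{Preliminaries}
We write $D(a,r)$ for the open disc with center $a$ and radius $r$,
and $\D=D(0,1)$. We put $A(x)=\kappa_1x$ in case a) and $A(x)=x+1$ in
case b), so that $\varphi\circ f=A\circ\varphi$.

For the following facts see~\cite{BS}. The sets $K^+$ and $K^-$ of
points with bounded forward, respectively backward, orbit are closed,
and $K=K^+\cap K^-$ is compact. The functions $G^\pm$ are continuous,
non-negative and plurisubharmonic, and they vanish exactly on~$K^\pm$.
The sets $K^\mp\cap\{G^\pm\leq c\}$ are bounded. By Liouville's
theorem it follows that {\em $G^\pm$ is not harmonic on any
non-constant entire curve contained in $K^\mp$.}

The next result is from~\cite[\S9]{BLS}; see also~\cite[\S5]{DL}.

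\begin{bls}
Every saddle point $q$ has transverse homoclinic points. A holomorphic
disc on which $G^+$ (respectively $G^-$) is not harmonic has a
transverse intersection with $W^s(q)$ (respectively $W^u(q)$).
\end{bls}

We also use two classical results of function theory;
see~\cite[\S XI.4]{Ne} and~\cite[Chapter~II]{Ga}.

\begin{dca}
An entire function of finite order has only finitely many asymptotic
values.
\end{dca}

\begin{wl}
If a compact set in $\C$ has connected complement, then every real
continuous function on its boundary is a uniform limit of harmonic
polynomials.
\end{wl}

Passing to an iterate of $f$ affects neither the hypotheses nor the
conclusions of our theorems, so we assume that $q$ is fixed. Let
$\lambda$ be its unstable multiplier. There is an injective
holomorphic immersion $\psi$ of $\C$ onto $W^u(q)\subset K^-$ with
$$\psi(0)=q,\qquad f(\psi(\zeta))=\psi(\lambda\zeta).$$
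This equation shows that the coordinates of $\psi$ have order at most
$\log d/\log|\lambda|$. We put $\Omega=\psi^{-1}(B)$. Then
$0\notin\Omega$ and $\psi(\Omega)\subset K$. Critical points
correspond to the zeros of $(\varphi\circ\psi)'$ in~$\Omega$.

\begin{la}\label{asymptotic}
Let $\zeta:[0,1)\to\C$ be a curve such that $\psi(\zeta(s))$ tends to
a non-periodic point $z\in\C^2$ as $s\to1$. Then $\zeta(s)$ has a
finite limit.
\end{la}

{\em Proof.} The cluster set of $\zeta(s)$ is a connected subset of
$\psi^{-1}(z)\cup\{\infty\}$, so it is one point. If this point is
$\infty$, then $z$ is an asymptotic value of~$\psi$. The asymptotic
values of $\psi$ form an invariant set, which is finite by the
Denjoy-Carleman-Ahlfors Theorem. So they are periodic, and the lemma
follows.
\medskip

It is known that $B$ is biholomorphic to~$\C^2$. We need coordinates
with constant Jacobian and with controlled behavior at infinity.

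\begin{la}\label{coordinates}
Let $D\subset\C$ be a disc. There is a holomorphic function $y$ on
$\varphi^{-1}(D)$ such that $\Phi=(\varphi,y)$ maps $\varphi^{-1}(D)$
biholomorphically onto $D\times\C$ with constant Jacobian. Moreover,
there are numbers $s_n\neq0$ with $s_{n+1}/s_n\to1/\kappa_2$ such
that, after a linear change of the variable in $\sigma$,
\begin{equation}\label{rescale}
\Psi_n(x,v):=f^n\bigl(\Phi^{-1}(x,s_nv)\bigr)\to\sigma(v)
\end{equation}
uniformly for $x\in D$ and $|v|\leq1$.
\end{la}

{\em Proof.} We first find, for $n\geq n_0$, injective holomorphic
maps $\theta_n:D\times D(0,2)\to B$ and constants $J_n\neq0$ with the
following properties. The limits in (i) and (ii) are uniform.
\begin{itemize}
\item[(i)] $\varphi(\theta_n(x,v))=A^n(x)$,
$\theta_n(x,v)\to\sigma(v)$, $J_n^{-1}\Jac\theta_n\to1$, and
$J_{n+1}/J_n\to\kappa_1$.
\item[(ii)] $f(\theta_n(x,v))=\theta_{n+1}(x,V_n(x,v))$, where
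$V_n(x,v)\to\kappa_2v$.
\item[(iii)] If $z\in\varphi^{-1}(D)$, then $f^n(z)$ lies in the image
of $\theta_n$ for all large~$n$.
\end{itemize}

In case a) we complete $\varphi$ to a system of local coordinates
$(\varphi,v)$ centered at $p$ and having constant Jacobian. We scale
$v$ so that its range includes $|v|\leq2$. Since $\Jac f$ is constant,
$f$ takes the form $(\kappa_1\varphi,\kappa_2v+Q(\varphi))$ with
$Q(0)=0$. We let $\theta_n(x,v)$ be the point with coordinates
$(\kappa_1^nx,v)$. Then (i)--(iii) are clear.

In case b) we use the local theory of Ueda~\cite{Ue} and
Hakim~\cite{Ha}; see also~\cite{DL}. There are coordinates $(u,v)$
centered at $p$, defined for small $|u|$ and $|v|<3$, in which
$$f(u,v)=\bigl(u+u^{k+1}+O(u^{k+2}),\ \kappa_2v+O(u)\bigr).$$
For a branch $u(w)$ of $(-kw)^{-1/k}$ and large $R$, the petal
$$\Pi=\{(u(w),v):\re w>R,\ |v|<2\}$$
is mapped into itself, $f$ increases $\re w$ by at least $1/2$ there,
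and $B=\bigcup_n f^{-n}(\Pi)$. With a suitable additive normalization
and a constant $\alpha$,
$$\varphi=w-\alpha\log w+o(1)$$
uniformly in $\Pi$ as $\re w\to\infty$.

By Rouch\'e's theorem, for $x$ in a bounded set and large $n$ the
equation $\varphi=x+n$ has a unique solution $w=w_n(x,v)$ within
distance $1$ of $x+n+\alpha\log n$. It satisfies
$w_n=x+n+\alpha\log n+o(1)$, and hence $\partial w_n/\partial x\to1$.
Let $\theta_n(x,v)$ be the point with coordinates $(u(w_n(x,v)),v)$.
Any solutions with $\re w\to\infty$ have the same asymptotics, so
uniqueness gives (ii) and (iii). Let $J(u,v)$ be the Jacobian of the
map from the coordinates $(u,v)$ to~$\C^2$. The chain rule gives
$J(0,\kappa_2v)=J(0,v)$, so $J(0,v)$ is constant. Thus (i) holds with
$J_n=J(0,0)u'(n)$.

Now we treat both cases together. Put $v_{n_0}(x)=0$ and
$v_{n+1}(x)=V_n(x,v_n(x))$. By (ii), $v_n\to0$ uniformly. Define
$$y_n(x,v)=\int_{v_n(x)}^v\Jac\theta_n(x,s)\,ds.$$
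Taking Jacobians in (ii) we obtain $y_{n+1}(x,V_n(x,v))=b\,y_n(x,v)$.
Thus
$$y=b^{-n}\,y_n\circ\theta_n^{-1}\circ f^n$$
does not depend on $n$, and by (iii) it is defined in all of
$\varphi^{-1}(D)$. The chain rule gives $\Jac\Phi=1$.

By (i), the functions $y_n(x,\cdot)/J_n$ and their derivatives tend
uniformly to the identity and to $1$, respectively. So for large $n$
they are univalent in $D(0,2)$, and their inverses tend to the
identity on~$\overline\D$. Put $s_n=b^{-n}J_n$. Then
$s_{n+1}/s_n\to\kappa_1/b=1/\kappa_2$, so that $s_n\to\infty$. It
follows that $\Phi$ is a bijection onto $D\times\C$ and that
(\ref{rescale}) holds. This proves the lemma.

\begin{la}\label{nonconstant}
The set $\Omega$ is not empty, and $\varphi\circ\psi$ is not constant
on any of its components.
\end{la}

{\em Proof.} Every level curve of $\varphi$ is an entire curve
$\ell(y)=\Phi^{-1}(c,y)$ in~$K^+$. It meets $W^u(q)$ by the
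Bedford-Lyubich-Smillie Theorem.

Suppose that $\varphi\circ\psi\equiv c$ on a component~$\Omega_0$.
Then $\psi=\ell\circ Y$ there, with $Y$ locally univalent. The curve
$\ell$ contains at most one periodic point. By Lemma~\ref{asymptotic},
a branch of $Y^{-1}$ can be continued, with values in $\Omega_0$,
along every path which avoids the corresponding value of~$y$. Hence
$\ell(\C)\subset K$, contrary to Liouville's theorem.

\section{Results needed for both theorems}
In this section we suppose that $\Omega_0$ is a non-empty union of
components of $\Omega$ and that
\begin{equation}\label{nocrit}
(\varphi\circ\psi)'\neq0\quad\text{everywhere in }\Omega_0.
\end{equation}
Both theorems will be proved by showing that this is impossible.

Let $\C'$ be the set of points which are not fixed by $A$, that is,
$\C\setminus\{0\}$ in case a) and $\C$ in case~b). For $c\in\C'$ we
choose $r>0$ so that the discs $A^n(D(c,4r))$, $n\in\Z$, are pairwise
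disjoint, and we apply Lemma~\ref{coordinates} to $D(c,4r)$. We
replace the first coordinate of $\Phi$ by $(\varphi-c)/r$, so that the
image of $\Phi$ is $D(0,4)\times\C$. Put
$$U=\{\zeta\in\Omega_0:\varphi(\psi(\zeta))\in D(c,4r)\},$$
and define on $U$ the functions
$$(X,Y)=\Phi\circ\psi,\qquad S(\zeta)=2+|\zeta|+|Y(\zeta)|.$$
The sets $\{\zeta\in U:|X|\leq3,\ S\leq T\}$ are compact. The sets
$\lambda^nU$ are pairwise disjoint, and therefore
\begin{equation}\label{area}
\int_U\frac{dm(\zeta)}{|\zeta|^2}\leq2\pi\log|\lambda|,
\end{equation}
where $dm$ is the area element.

We call a plane set {\em $\eta$-porous} if for each $R\geq1$ it is
disjoint from some closed disc of radius $\eta R$ whose center has
modulus at most~$R$. The closed sets $\psi^{-1}(K)$ and $E$ are
different from $\C$, and they are invariant under multiplication by
$\lambda$ and $\kappa_2$, respectively. So there are closed discs
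$\Delta,\Delta'\subset\D$ whose images $\psi(\Delta)$ and
$\sigma(\Delta')$ do not meet~$K$. The set $U$ avoids all discs
$\lambda^n\Delta$. By (\ref{rescale}), $Y(U)$ avoids $s_n\Delta'$ for
large~$n$. Dividing $y$ and all $s_n$ by one large constant, we may
thus assume that {\em $U$ and $Y(U)$ are $\eta$-porous} for some
$\eta\in(0,1)$.

For a holomorphic function $Z$ with $Z'\neq0$ on an open subset of $U$
we put
$$\mu_Z=\frac{|Y'|}{(1+|Y|)\,|Z'|}.$$

\begin{prop}\label{unbounded}
For some $c\in\C'$ the function $\mu_X$ is unbounded on the set
$\{\zeta\in U:|X|<1\}$.
\end{prop}

{\em Proof.} Suppose not. We claim that a branch of
$(\varphi\circ\psi)^{-1}$ with values in $\Omega_0$ can be continued
along every polygonal path in~$\C'$. Let the lift $\zeta(s)$ be
defined for $s<s_1$, and let $c$ be the point of the path with
parameter~$s_1$. In the coordinates belonging to $c$ we have
$|dY|\leq C(1+|Y|)|dX|$ along the lift, for $s$ near~$s_1$. So $Y$ has
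a finite limit, and $\psi(\zeta(s))$ tends to a point of
$\varphi^{-1}(c)$. This point is not periodic. By
Lemma~\ref{asymptotic}, $\zeta(s)$ has a finite limit. The limit lies
in $\Omega$, hence in $\Omega_0$, and (\ref{nocrit}) allows us to
continue the lift.

By the monodromy theorem there is an entire function
$h:\C\to\Omega_0$ such that $\varphi\circ\psi\circ h$ is a universal
covering of~$\C'$. Then $\psi\circ h$ is a non-constant entire curve
in $K$, which is impossible.
\medskip

From now on $c$ is fixed as in Proposition~\ref{unbounded}. The letter
$C$ denotes positive constants which may change from line to line.
They do not depend on the points, on the approximations, or on the
parameters $n$, $t$, $T$ which appear below.

Let $L\geq2$ be a Lipschitz constant for $f$ on a ball containing the
closed $1$-neighborhood of~$K$. By induction,
\begin{equation}\label{lip}
\|f^n(z')-f^n(z)\|\leq L^n\|z'-z\|\quad\text{if }z\in K
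\text{ and }\|z'-z\|\leq L^{-n}.
\end{equation}

\begin{la}\label{poly}
There exists $M\geq1$ with the following property. Let $\zeta_0\in U$,
$|X(\zeta_0)|\leq3$ and $S(\zeta_0)\leq T$. Then $\Phi$ is defined in
the ball of radius $T^{-M}$ about $\psi(\zeta_0)$, and $(X,Y)$ is
defined in $D(\zeta_0,T^{-M})$. Each of these maps differs there by at
most $1/4$ from its value at the center. In particular,
$|X'(\zeta_0)|\leq T^M$ and $|Y'(\zeta_0)|\leq T^M$.
\end{la}

{\em Proof.} Note that $T\geq2$. For $n\geq n_1$ the maps $\Psi_n$ are
injective and uniformly bounded on $D(0,4)\times\D$, and their
Jacobians are constants of modulus at least $e^{-Cn}$. Choose $n$ with
$n_1\leq n\leq C\log T$ and $|s_n|\geq2T$. In the ball of radius $1/4$
about $(X(\zeta_0),Y(\zeta_0)/s_n)$, the first and second derivatives
of $\Psi_n$ are bounded by $C$, and $\|(D\Psi_n)^{-1}\|\leq T^C$. By
the inverse function theorem, $\Psi_n^{-1}$ is defined and
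$T^C$-Lipschitz in a ball of radius $T^{-C}$ about
$f^n(\psi(\zeta_0))$. The map $\Phi$ is obtained from
$\Psi_n^{-1}\circ f^n$ by multiplying the second coordinate by $s_n$,
and $|s_n|\leq T^C$. Since $\psi(\zeta_0)\in K$, the assertion about
$\Phi$ follows from~(\ref{lip}).

Next write $\psi(\zeta)=f^j(\psi(\lambda^{-j}\zeta))$ with
$|\lambda|^j\geq T$ and $j\leq C\log T$. Applying (\ref{lip}) again
and increasing $M$, we obtain the assertion about $(X,Y)$. The last
statement is Cauchy's estimate.
\medskip

The next lemma turns a large value of $\mu_Z$ into a much larger one.
It depends on the absence of zeros of~$Z'$.

\begin{la}\label{growth}
There exists $N>1$, depending only on $\eta$, with the following
property. Let $Z$ be holomorphic in an open set $V\subset U$, with
$Z'\neq0$. Suppose that $m:=\mu_Z(\zeta_0)\geq N^4$ and that the set
$$F=\{\zeta\in V:|Z(\zeta)-Z(\zeta_0)|\leq Nm^{-1/2},\
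S(\zeta)\leq NS(\zeta_0)\}$$
is compact. Then $\mu_Z\geq m^{5/4}$ at some point of~$F$.
\end{la}

{\em Proof.} Put $R_1=1+|Y(\zeta_0)|$ and $R_2=1+|\zeta_0|$. Let $a_1$
and $a_2$ be the centers of the discs given by the porosity of $Y(U)$
at the scale $R_1$ and of $U$ at the scale~$R_2$. Define
$$w_1=\frac{Y-a_1}{R_1},\qquad w_2=\frac{\zeta-a_2}{R_2},\qquad
w_3=m^{1/2}\bigl(Z-Z(\zeta_0)\bigr).$$
Then $|w_1|$ and $|w_2|$ exceed $\eta$ in $V$ and are at most $2$
at~$\zeta_0$. Put $R=\eta(2/\eta)^8$ and $N=2R$. The open set
$$V_0=\{\zeta\in V:|w_1|<R,\ |w_2|<R,\ |w_3|<2R\}$$
contains $\zeta_0$, and its closure lies in~$F$. The function
$$\beta=\frac{\log(|w_1|/\eta)+\log(|w_2|/\eta)}{\log(R/\eta)}
+\frac{R^2-|w_1|^2+|w_3|^2}{4R^2}$$
satisfies $\beta\geq0$ in $\overline{V_0}$, $\beta\geq1$ on
$\partial V_0$, and $\beta(\zeta_0)\leq1/2$.

Since $Z'\neq0$, the function $u=\log|w_1'/w_3'|$ is subharmonic. We
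have $u(\zeta_0)=\frac12\log m>0$. Let $H$ be the maximum of $u$
on~$\overline{V_0}$. The Laplacian of $\beta$ equals
$(|w_3'|^2-|w_1'|^2)/R^2$, which is negative where $u>0$. Thus
$u-H\beta$ is subharmonic in $V_0\cap\{u>0\}$, and it is non-positive
on the boundary of this set. Evaluating at $\zeta_0$ we obtain
$H\geq\log m$. At a point of $\overline{V_0}$ where $u=H$ we have
$$\mu_Z\geq\frac{R_1m^{3/2}}{1+|Y|}\geq\frac{m^{3/2}}{N}
\geq m^{5/4}.$$
This proves the lemma.
\medskip

Now let $t$ be a large integer, and put
$$T=e^t,\qquad\delta=\exp(-t^4),$$
$$U_t=\{\zeta\in U:|X|<3,\ S<T\},\qquad
F_t=\{\zeta\in U:|X|\leq2,\ S\leq T/2\}.$$
The set $F_t$ is compact. By Lemma~\ref{poly},
$D(\zeta,T^{-M})\subset U_t$ for $\zeta\in F_t$. Taking a maximal
$\frac12T^{-M}$-separated subset of $F_t$ as the set of centers, we
cover $F_t$ by discs $D_i$ of radius $\frac12T^{-M}$. {\em The number
of these discs is at most $e^{Ct}$.}

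By an {\em approximation} we mean a holomorphic function $Z$ in $U_t$
such that
$$Z'\neq0,\qquad|Z-X|\leq1/T,\qquad|Z'-X'|\leq1/T.$$
By (\ref{nocrit}), $X$ itself is an approximation. For every
approximation, $\log(2T^M/|Z'|)$ is a positive harmonic function
in~$U_t$. By Harnack's inequality, its values at two points of one
disc $D_i$ differ by a factor of at most~$9$. So for large $t$,
\begin{equation}\label{harnack}
\inf_{D_i}|Z'|<\delta\quad\text{implies}\quad
\sup_{D_i}|Z'|\leq\delta^{1/10}.
\end{equation}
We write $\rho(\zeta)=\max\{|\zeta|,|Y(\zeta)|\}$.

\begin{prop}\label{tract}
For all large $t$ and every approximation $Z$ there is a domain $\T$
with $\overline\T\subset F_t$ such that the harmonic function
$u=\log(\delta/|Z'|)$ is positive in $\T$ and has the following
properties.
\begin{itemize}
\item[(i)] There is a point $\zeta_*\in\T$ with $S(\zeta_*)\leq t^C$
and $u(\zeta_*)\geq1$.
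\item[(ii)] We have $u=0$ on $\partial\T\cap\{\rho<T/5\}$.
\item[(iii)] If $D(\zeta,s)\subset\T$ and $u$ vanishes at a boundary
point of this disc, then $u(\zeta)\leq T^{M+2}$.
\end{itemize}
\end{prop}

{\em Proof.} Fix $m\geq N^4$ so large that the numbers
$m_k=m^{(5/4)^k}$ satisfy $N\sum_{k\geq0}m_k^{-1/2}\leq1/4$. By
Proposition~\ref{unbounded} we can fix $\zeta_0\in U$ with
$|X(\zeta_0)|<1$ and $\mu_X(\zeta_0)>m$. For large $t$ we then have
$\mu_Z(\zeta_0)>m$. Repeated application of Lemma~\ref{growth} with
$V=U_t$ gives points $\zeta_k$ with
$$\mu_Z(\zeta_k)\geq m_k,\quad S(\zeta_k)\leq N^kS(\zeta_0),\quad
|Z(\zeta_k)-Z(\zeta_0)|\leq N\sum_{j<k}m_j^{-1/2}.$$
This is legitimate as long as $N^kS(\zeta_0)\leq T/2$. Indeed, each
set $F$ that occurs is then closed in $U_t$ and contained in
$F_t\cap\{|X|\leq3/2\}$, so it is compact. We stop at the first $k$
with $(5/4)^k\geq t^5$ and put $\zeta_*=\zeta_k$. As $k\leq C\log t$,
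we have $N^kS(\zeta_0)\leq t^C\leq T/2$. By Lemma~\ref{poly},
$$|Z'(\zeta_*)|\leq|Y'(\zeta_*)|/m_k\leq t^Cm^{-t^5}\leq\delta/e.$$

Let $\T$ be the component containing $\zeta_*$ of the set
$$\{\zeta\in U_t:|X|<2,\ \rho<T/5,\ |Z'|<\delta\}.$$
Then $\overline\T\subset F_t$, and (i) holds. Every point of $\T$ is
joined to $\zeta_*$ by a chain of distinct discs $D_i$ which meet
$\T$, and such a chain has at most $e^{Ct}$ members. By
(\ref{harnack}), $|Z-Z(\zeta_*)|\leq e^{Ct}\delta^{1/10}$ in~$\T$.
Since $|X(\zeta_*)|\leq3/2$, it follows that $|X|<2$ on $\overline\T$
for large~$t$. This gives~(ii).

Finally, let $\zeta'$ be a boundary point as in (iii). Harnack's
inequality in $D(\zeta,s)$ gives $u(\zeta)\leq2s|\nabla u(\zeta')|$.
The function $u+\log(2T^M/\delta)$ is positive and harmonic in
$D(\zeta',T^{-M})$, so that
$$|\nabla u(\zeta')|\leq2T^M\log(2T^M/\delta)\leq Ct^4T^M.$$
As $s\leq T$, we obtain (iii), and the proposition is proved.
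\medskip

To contradict (iii) we will use a standard growth estimate for
subharmonic functions which are supported on a thin set.

\begin{la}\label{thin}
Let $W\subset\C\setminus\{0\}$ be open, with
$\int_W|z|^{-2}dm(z)\leq a$. Let $w$ be subharmonic in $D(0,R)$, with
$0\leq w\leq1$ and $w=0$ outside~$W$. Then for every integer $k\geq1$,
$$w(z)\leq(11a/k)^k\quad\text{for }|z|\leq2^{-k}R.$$
\end{la}

{\em Proof.} Put $r_j=2^{-j}R$ and $M_0=1$. For $j\geq1$ let $M_j$ be
the maximum of $w$ on $|z|=r_j$, and let $a_j$ be the integral of
$|z|^{-2}$ over $W\cap\{r_j/2<|z|<2r_j\}$. The area of the last set is
at most $4r_j^2a_j$. The mean value inequality in discs of radius
$r_j/2$ gives $M_j\leq(16/\pi)a_jM_{j-1}$. Since $\sum a_j\leq2a$, the
inequality between the arithmetic and geometric means gives
$M_k\leq(32a/(\pi k))^k$, as required.

\section{Proof of Theorem 1 and the Corollary}
We need many pieces of $W^u(q)$ which are close to one another, but
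not too close. They are provided by the usual construction of a
horseshoe; compare~\cite[\S6.5]{KH}. We identify a function $g$ on
$\D$ with the curve $\{\chi(\xi,g(\xi)):\xi\in\D\}$, where $\chi$ is
the chart in the following lemma.

\begin{la}\label{horseshoe}
After a linear change of the variable in $\psi$, there is an injective
holomorphic map $\chi$ from a neighborhood of $\overline\D^2$ to
$\C^2$, with constant Jacobian and $\chi(\xi,0)=\psi(\xi)$, which has
the following property. For every $n\geq1$ there is a family $\G_n$ of
$2^n$ holomorphic functions on $\D$ whose graphs are open subsets of
$W^u(q)$, and such that
$$|g|\leq2^{-n}\quad\text{and}\quad|g-h|\geq e^{-Cn}$$
everywhere in $\D$, for all distinct $g,h\in\G_n$.
\end{la}

{\em Proof.} Let $e_s$ be a stable eigenvector at $q$, with eigenvalue
$\lambda_s$. We rescale $\psi$ so that $\psi(\overline\D)$ is small,
and for small $\varepsilon>0$ we put
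$$\chi(\xi,\tau)=\psi(\xi)
+\frac{\varepsilon\tau}{\det(\psi'(\xi),e_s)}\,e_s.$$
This map is injective near $\overline\D^2$ and has
Jacobian~$\varepsilon$.

Let $\xi_0=0$, and let $\psi(\xi_1)$ be a transverse homoclinic point
with $0<|\xi_1|<1/2$. Put $\Delta_i=D(\xi_i,|\xi_1|/3)$. Let $\G$ be
the set of holomorphic functions on $\D$ with
$|g|\leq\varepsilon_0<1$. If $\varepsilon_0$ is small, then the part
of the graph of $g\in\G$ over $\Delta_i$ crosses $W^s(q)$ near
$\psi(\xi_i)$, with transversality uniform in~$g$. By the inclination
lemma there is a large $l$, independent of $g$, such that the image of
this part under $f^l$ contains the graph of a function
$\Gamma_ig\in\G$. Here $\Gamma_0$ is the $l$-th iterate of the local
graph transform at~$q$. In our chart $f$ multiplies $\tau$ by a factor
close to $\lambda_s$, so we may assume that
$\sup|\Gamma_0g|\leq\frac12\sup|g|$.

Let $\G_n$ consist of the functions
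$\Gamma_0^n\Gamma_{i_1}\cdots\Gamma_{i_n}(0)$ with $i_k\in\{0,1\}$.
They are bounded by $2^{-n}$, and their graphs are open subsets of
$W^u(q)$. Let $z$ and $z'$ lie on graphs given by different sequences
$(i_k)$. Their first $2n$ iterates under $f^{-l}$ stay in
$\chi(\D^2)$, and at some step one of them lies over $\Delta_0$ and
the other over~$\Delta_1$. Since $f^{-l}$ is Lipschitz on bounded
sets, $\|z-z'\|\geq e^{-Cn}$. This proves the lemma.
\medskip

{\em Proof of Theorem~\ref{t1}.} Suppose that there are no critical
points. We normalize $\psi$ as in Lemma~\ref{horseshoe} and apply
Section~3 with $\Omega_0=\Omega$. For large $t$ put
$$\Lambda=\lambda^{t^2},\qquad
\Theta(\zeta,\tau)=f^{t^2}\bigl(\chi(\zeta/\Lambda,\tau)\bigr),\qquad
(P,Q)=\Phi\circ\Theta.$$
Then $\Theta(\zeta,0)=\psi(\zeta)$. Let $\zeta_0\in U_t$. As
$\psi(\zeta_0/\Lambda)\in K$, it follows from (\ref{lip}) and
Lemma~\ref{poly} that $(P,Q)$ is defined in a bidisc of radius
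$e^{-Ct^2}$ about $(\zeta_0,0)$, where it differs from its central
value by at most $1/4$. So in the bidisc of half this radius its first
and second derivatives are bounded by $e^{Ct^2}$. Its Jacobian
$$J=P_\zeta Q_\tau-P_\tau Q_\zeta$$
is a constant, and $|J|\geq e^{-Ct^2}$.

For $g\in\G_{t^3}$ we define holomorphic functions on $U_t$ by
$$X_g(\zeta)=P(\zeta,g(\zeta/\Lambda)),\qquad
Y_g(\zeta)=Q(\zeta,g(\zeta/\Lambda)).$$
Since $|g|\leq2^{-t^3}$ and $|\zeta/\Lambda|\leq1/2$, these are well
defined for large $t$, and
\begin{equation}\label{close}
|X_g-X|+|X_g'-X'|+|Y_g'-Y'|\leq e^{Ct^2}2^{-t^3}.
\end{equation}
The map $\zeta\mapsto\Theta(\zeta,g(\zeta/\Lambda))$ is a local
parametrization of $W^u(q)$. As there are no critical points anywhere
on $W^u(q)$, we have $X_g'\neq0$. So every $X_g$ is an approximation.

We say that $g$ is {\em flat} on the disc $D_i$ if
$\inf_{D_i}|X_g'|<\delta$. We claim that {\em if two distinct
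functions $g,h\in\G_{t^3}$ are flat on $D_i$, then}
\begin{equation}\label{affine}
|Y'(\zeta)-Y'(\zeta')|\leq e^{Ct}|\lambda|^{-t^2}\quad
\text{for all }\zeta,\zeta'\in D_i.
\end{equation}

To prove this, put $\omega(\zeta)=(h-g)(\zeta/\Lambda)$. Then
$e^{-Ct^3}\leq|\omega|\leq2^{1-t^3}$, and in particular
$\delta^{1/10}\leq|\omega|^2$. The harmonic function $\log|h-g|$ is
bounded in modulus by $Ct^3$ in $\D$, so
\begin{equation}\label{omega}
|\omega'/\omega|\leq Ct^3/|\Lambda|\quad\text{in }U_t.
\end{equation}
In the next two formulas $P_\tau$ and $Q_\tau$ are evaluated at
$(\zeta,g(\zeta/\Lambda))$. The chain rule and Taylor's formula give
$$X_g'Q_\tau-Y_g'P_\tau=J,\qquad
X_h-X_g=\omega P_\tau+O\bigl(e^{Ct^2}|\omega|^2\bigr).$$
By (\ref{harnack}), both $|X_g'|$ and $|X_h'|$ are at most
$\delta^{1/10}$ in~$D_i$. Hence $X_h-X_g=s+O(\delta^{1/10})$ in $D_i$
for some constant~$s$. We multiply the second formula by $Y_g'$ and
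insert the first. This yields
$$sY_g'=-J\omega+O\bigl(e^{Ct^2}|\omega|^2\bigr)
=-J\omega\Bigl(1+O\bigl(e^{Ct^2}2^{-t^3}\bigr)\Bigr)
\quad\text{in }D_i.$$
Thus $sY_g'\neq0$, and by (\ref{omega}),
$$\frac{Y_g'(\zeta)}{Y_g'(\zeta')}
=1+O\Bigl(\frac{t^3}{|\Lambda|}\Bigr)\quad
\text{for }\zeta,\zeta'\in D_i.$$
Together with (\ref{close}) and the bound $|Y'|\leq T^M$, this
proves~(\ref{affine}).

For each disc $D_i$ on which exactly one function of $\G_{t^3}$ is
flat, we discard that function. There are $2^{t^3}$ functions and at
most $e^{Ct}$ discs, so some function $g$ remains. Then
(\ref{affine}) holds on every disc on which $g$ is flat.

We apply Proposition~\ref{tract} with $Z=X_g$. The function $g$ is
flat on each disc $D_i$ which meets~$\T$. Summing (\ref{affine}) along
chains of at most $e^{Ct}$ such discs, we find that
$$|Y'-Y'(\zeta_*)|\leq e^{Ct}|\lambda|^{-t^2}$$
on all of them. Integration along the same chains gives
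$$|Y(\zeta)-Y(\zeta_*)-Y'(\zeta_*)(\zeta-\zeta_*)|\leq1
\quad\text{for }\zeta\in\overline\T,$$
if $t$ is large. The numbers $|\zeta_*|$, $|Y(\zeta_*)|$ and
$|Y'(\zeta_*)|$ are at most $t^C$, by Proposition~\ref{tract}(i) and
Lemma~\ref{poly}. Therefore
$$|Y(\zeta)|\leq t^C(1+|\zeta|)\quad\text{for }\zeta\in\overline\T.$$
So $\rho<T/5$ on $\overline\T\cap D(0,\sqrt T)$, and by
Proposition~\ref{tract}(ii) we have $u=0$ on
$\partial\T\cap D(0,\sqrt T)$. Extended by zero outside $\T$, the
function $u$ is thus subharmonic in $D(0,\sqrt T)$.

Let $\zeta\in\T$ with $|\zeta|<\sqrt T/2$. Since $0\notin\T$, the
point of $\partial\T$ nearest to $\zeta$ lies in $D(0,\sqrt T)$.
Proposition~\ref{tract}(iii) gives $u(\zeta)\leq T^{M+2}$. In view of
(\ref{area}) we can apply Lemma~\ref{thin} to $u/T^{M+2}$, with $W=U$,
$R=\sqrt T/2$ and $k=\lfloor t/2\rfloor$. For large $t$ we have
$|\zeta_*|\leq t^C\leq2^{-k}R$, and so
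$$1\leq u(\zeta_*)\leq e^{(M+2)t}
\left(\frac{22\pi\log|\lambda|}{k}\right)^k.$$
The right hand side tends to $0$ as $t\to\infty$. This contradiction
proves Theorem~\ref{t1}.
\medskip

{\em Proof of the Corollary.} The function $G^+\circ\gamma$ is
continuous, so its Laplacian has no atoms. We may therefore restrict
$\gamma$ to a disc on which it is an embedding and $G^+\circ\gamma$ is
still not harmonic. By the Bedford-Lyubich-Smillie Theorem, it crosses
$W^s(q)$ transversely at a point~$\gamma(z_0)$. The inclination lemma
gives univalent functions $h_n$ on $\D$ such that $h_n\to z_0$ and
$f^n\circ\gamma\circ h_n\to\psi$ uniformly.

By Theorem~\ref{t1} and Lemma~\ref{nonconstant},
$(\varphi\circ\psi)'$ has an isolated zero. Its zero set is invariant
under division by $\lambda$, so we may take this zero in~$\D$. Near
it,
$$A^n\circ\varphi\circ\gamma\circ h_n\to\varphi\circ\psi.$$
By Hurwitz's theorem, $(\varphi\circ\gamma)'$ has zeros tending
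to~$z_0$. There are infinitely many of them, because
$\gamma(z_0)\notin B$.

The horn map is the quotient by integer translations of
$\varphi\circ\gamma$, where $\gamma$ is the outgoing Fatou
parametrization~\cite{BSU}. This $\gamma$ is a non-constant entire
curve in $K^-$, so $G^+\circ\gamma$ is not harmonic. The Corollary is
proved.

\section{Proof of Theorem 2}
Suppose that (\ref{nocrit}) holds for one component $\Omega_0$
of~$\Omega$. Other pieces of $W^u(q)$ may now contain critical points,
so the comparison made in Section~4 is not available. Instead we use
the hypothesis on $E$ to extend Lemma~\ref{thin} to the variable~$Y$.

\begin{la}\label{thin2}
Under the hypothesis of Theorem~\ref{t2}, for every $\nu>0$ there
exists $R_0$ with the following property. Let $R\geq R_0$, and let $V$
be an open set with compact closure in~$U$. Let $w\geq0$ be continuous
on $\overline V$, subharmonic in $V$, and zero on
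$\partial V\cap\{\rho\leq R^2\}$. Denote by $\mathcal M(r)$ the
maximum of $w$ on $\overline V\cap\{\rho\leq r\}$, or $0$ if this set
is empty. Then
$$\mathcal M(R)\leq R^{-\nu}\mathcal M(R^2).$$
\end{la}

{\em Proof.} If $W$ is a component of the interior of $E$, then the
sets $\kappa_2^nW$ are pairwise disjoint. Hence Lemma~\ref{thin}
applies to every such $W$, and also to $U$, with
$$a=2\pi\max\{\log|\lambda|,\ \log|1/\kappa_2|\}.$$
Put $\varepsilon_k=(11a/k)^k$, where $k>11a$ will be chosen later.

The compact set $E_0=E\cap\overline\D$ has connected complement, by
the maximum principle for $G^-\circ\sigma$. By the Walsh-Lebesgue
Theorem there is a harmonic polynomial $H$ which satisfies, on
$\partial E_0$,
$$0<H<2,\qquad H<\varepsilon_k\ \text{ for }|v|\leq1/2,\qquad
H>1\ \text{ for }|v|=1.$$
Then $0<H<2$ on~$E_0$. Let $W$ be a component of the interior
of~$E_0$. The function which equals $\frac12(H-\varepsilon_k)^+$ in
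$W$ and $0$ elsewhere is subharmonic in $D(0,1/2)$. So
Lemma~\ref{thin} gives
$$H\leq3\varepsilon_k\quad\text{on }E_0\cap\{|v|\leq2^{-k-1}\}.$$

For $\zeta\in U$ we have $\Psi_n(X,Y/s_n)=f^n(\psi(\zeta))\in K$. By
(\ref{rescale}), the sets $\overline\D\cap s_n^{-1}Y(U)$ accumulate
only on~$E_0$. Thus for large $n$ the harmonic function $h=H(Y/s_n)$
on $U$ satisfies $h>0$ where $|Y|\leq|s_n|$, $h>1$ where $|Y|=|s_n|$,
and $h<4\varepsilon_k$ where $|Y|\leq2^{-k-1}|s_n|$.

Take such an $n$ with $|s_n|\leq R^2$. Consider the function which
equals $(w-\mathcal M(|s_n|)h)^+$ in $V\cap\{\rho<|s_n|\}$ and $0$ in
the rest of $D(0,|s_n|)$. At a boundary point of
$V\cap\{\rho<|s_n|\}$ inside this disc we have $w=0$ or $|Y|=|s_n|$.
So our function is continuous and subharmonic in $D(0,|s_n|)$. It
vanishes outside $U$ and is bounded by $\mathcal M(|s_n|)$.
Lemma~\ref{thin} now gives
$$\mathcal M(2^{-k-1}|s_n|)\leq5\varepsilon_k\,\mathcal M(|s_n|).$$
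Let $C_1>1$ be an upper bound for $|s_{n+1}/s_n|$. It follows that
$$\mathcal M\bigl(r/(2^{k+1}C_1)\bigr)\leq
5\varepsilon_k\,\mathcal M(r)\quad\text{for }r_0(k)\leq r\leq R^2,$$
where $r_0(k)$ does not depend on $V$ or~$w$. Starting from $r=R^2$,
we use this inequality $\lfloor\log R/\log(2^{k+1}C_1)\rfloor$ times.
Since $k^{-1}\log(1/\varepsilon_k)\to\infty$, the lemma follows if we
choose first $k$ and then $R_0$ large enough.
\medskip

{\em Proof of Theorem~\ref{t2}.} We apply Proposition~\ref{tract} with
$Z=X$, and put $\nu=8(M+3)$. For large $t$ we have
$\rho(\zeta_*)\leq T^{1/8}$. By Lemma~\ref{thin2} with $V=\T$, $w=u$
and $R=T^{1/8}$, there is a point $\zeta\in\T$ with
$$\rho(\zeta)\leq T^{1/4},\qquad u(\zeta)\geq T^{M+3}.$$
Let $V=D(\zeta,s)$ be the largest disc about $\zeta$ contained in
$\T$, and let $\zeta'\in\partial V\cap\partial\T$. Since $0\notin\T$,
we have $s\leq T^{1/4}$. By Proposition~\ref{tract}(iii),
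$u(\zeta')\neq0$. As $|\zeta'|\leq2T^{1/4}$,
Proposition~\ref{tract}(ii) shows that $|Y(\zeta')|\geq T/5$.

By Lemma~\ref{poly}, $|Y|\geq T/6$ in $D(\zeta',T^{-M})$. This disc
therefore does not contain $\zeta$, and it meets $\partial V$ in an
arc of length at least $T^{-M}$. Let $w$ be harmonic in $V$, with
continuous boundary values in $[0,1]$ which vanish outside this arc
and equal $1$ on its middle half. Then
$$w(\zeta)\geq\frac{T^{-M}}{4\pi s}\geq T^{-M-1}.$$
On the other hand, $w=0$ on $\partial V\cap\{\rho\leq T^{1/2}\}$. So
Lemma~\ref{thin2} with $R=T^{1/4}$ gives $w(\zeta)\leq T^{-2M-6}$.
This contradiction proves Theorem~\ref{t2}.

\end{document}
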